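# Exact minimax rates for integral functionals of a density and its derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many summaries of a density $f$ are integrals of a smooth function of $f$ and its partial derivatives up to order $k$. Birgé and Massart (1995) gave a lower bound for estimating such functionals, and later work matched it on the real line. We determine the minimax rate, up to constants, for every smooth integrand, every dimension $d$ and every Hölder smoothness $s>k$, for densities on the torus that are bounded away from zero. The rate is $n^{-\gamma}$ with
$$\gamma=\min_{j\ge1}\frac{js-\ell_j}{2s+d-d/j},$$
where the integers $\ell_j$ are read off the Euler–Lagrange expression of the integrand. The Birgé–Massart exponent is therefore always attainable. Below their root-$n$ threshold, it is optimal exactly when the integrand is nondegenerate. Root-$n$ estimation is possible if and only if $s\ge\ell_2+d/4$, where $\ell_2$ is the order of the Euler–Lagrange expression. At lower smoothness, cubic and higher variations can determine the rate. For the Monge–Ampère energy it has $d$ elbows.

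## 1 Introduction

### 1.1 Background

Let $X_1,\dots,X_n$ be independent observations from a density $f$ of smoothness $s$ in $d$ dimensions. Entropy, Fisher information and the roughness measures used in bandwidth selection all have the form
$$T(f)=\int\varphi\big(x,(\partial^\alpha f(x))_{|\alpha|\le k}\big)\,dx. \tag{1}$$
For $\int (f^{(k)})^2$ on the line, Bickel and Ritov (1988) found that the minimax rate has an elbow at $s=2k+1/4$; see also Donoho and Nussbaum (1990). Birgé and Massart (1995) considered general smooth $\varphi$. They obtained root-$n$ estimators above the elbow, a lower bound below it, and some multivariate extensions. The $d$-dimensional form of their exponent is
$$\gamma_{\rm BM}=\min\Big\{\frac12,\ \frac{4(s-k)}{4s+d}\Big\}. \tag{2}$$

On the line, this exponent was attained by Kerkyacharian and Picard (1996) for $k=0$ and by Laurent (1997) for $k\ge1$. For functionals without derivatives, further results include efficient estimation (Laurent, 1996), higher-order estimators (Tchetgen et al., 2008) and adaptation (Mukherjee et al., 2015). Different rates arise when the integrand is singular on the range of the density (Han et al., 2020; Goldenshluger and Lepski, 2022).

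For smooth integrands, two questions have, to our knowledge, remained open. The first is whether (2) can always be attained when derivatives are present in several dimensions. A second-order expansion around a rate-optimal density estimator leaves a remainder of order $n^{-3(s-k)/(2s+d)}$, which is small enough only if $s\ge d/4$.

The second is what the rate is for a degenerate integrand. The lower bound (2) comes from the top-order part of the second variation, that is, from the condition
$$\sum_{|\alpha|=|\beta|=k}\frac{\partial^2\varphi}{\partial z_\alpha\partial z_\beta}(x,z)\,\xi^{\alpha+\beta}\not\equiv0. \tag{3}$$
When $d\ge2$, this can fail even though $\varphi$ is nonlinear in its highest derivatives. Hessian determinants are the basic example (Ball et al., 1981).

### 1.2 Method and contribution

We answer both questions.

1. We find the minimax rate of every nonconstant functional (1) with smooth $\varphi$. The upper and lower bounds agree up to constants, including at the elbows.
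2. We show that the order of the Euler–Lagrange expression determines the root-$n$ threshold. Strictly above this threshold our estimator is efficient.
3. We show that the quadratic term need not determine the rate of a smooth integral functional. For each $j\ge3$ there are a functional and an interval of smoothness on which the variation of order $j$ is strictly the hardest to estimate.

The estimator expands $T$ around a smoothed pilot and estimates the terms by U-statistics. This strategy is classical (Nemirovski, 2000). Hyperbolic truncation of higher-order terms appears in Kerkyacharian and Picard (1996) and Robins et al. (2008), and our splitting by frequency is in the spirit of Bony (1981). The lower bound uses moment matching (Lepski et al., 1999; Cai and Low, 2011) and conditioning on cell counts (Birgé and Massart, 1995; Robins et al., 2009).

The new steps are a bound on each variation that retains all cancellations from integration by parts, and a truncation rule that imposes one constraint for each order of the Hoeffding decomposition. Together they reduce all interactions between frequencies to interactions at a single frequency, where the lower bound applies.

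### 1.3 Notation and organization

We work on the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Let $\lfloor s\rfloor$ be the largest integer strictly below $s$, and put $|w|_r=\max_{|\alpha|\le r}\|\partial^\alpha w\|_\infty$. The norm $\|w\|_{C^s}$ is $|w|_{\lfloor s\rfloor}$ plus the largest Hölder seminorm, with exponent $s-\lfloor s\rfloor$, of a derivative of order $\lfloor s\rfloor$.

If $F$ is a function of $x$ and finitely many variables $z_\alpha$, then $F[f]$ is the function of $x$ obtained by setting $z_\alpha=\partial^\alpha f(x)$. For compactly supported $G$ we write $G_\lambda=\lambda^dG(\lambda\,\cdot)$, periodized when used on the torus. Constants in $\lesssim$ and $\asymp$ do not depend on $n$, on the frequencies, or on $f$ within its class. We always take $n$ large.

Section 2 constructs the estimator, Section 3 states the results, Section 4 gives examples, and Section 5 concludes. The proofs are in Appendices A to C.

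## 2 Variations and the estimator

### 2.1 The model and the orders of the variations

For $L>1$, let
$$\mathcal F(s,L)=\Big\{f:\ \int f=1,\ f\ge1/L,\ \|f\|_{C^s}\le L\Big\},\qquad
R_n=\inf_{\widetilde T}\sup_{f\in\mathcal F(s,L)}\big[\mathbb E_f\{\widetilde T-T(f)\}^2\big]^{1/2}.$$
The $j$-th variation of $T$ at a smooth positive function $g$ is the symmetric multilinear form
$$T_g^{(j)}(v_1,\dots,v_j)=\partial_{t_1}\cdots\partial_{t_j}T\Big(g+\sum_it_iv_i\Big)\Big|_{t=0}.$$

Let $D_a=\partial/\partial x_a+\sum_\alpha z_{\alpha+1_a}\partial/\partial z_\alpha$ be the total derivative, where $1_a$ is the $a$-th unit multi-index. The Euler–Lagrange expression is
$$\mathcal E=\sum_{|\alpha|\le k}(-1)^{|\alpha|}D^\alpha\frac{\partial\varphi}{\partial z_\alpha}.$$
For a tuple $\boldsymbol\alpha=(\alpha_2,\dots,\alpha_j)$ of multi-indices, put
$$\mathcal E_{\boldsymbol\alpha}=\frac{\partial^{j-1}\mathcal E}{\partial z_{\alpha_2}\cdots\partial z_{\alpha_j}},\qquad|\boldsymbol\alpha|=|\alpha_2|+\dots+|\alpha_j|.$$

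**Definition 2.1.** Set $\ell_1=0$. For $j\ge2$ set $\ell_j=\max\{|\boldsymbol\alpha|:\mathcal E_{\boldsymbol\alpha}\not\equiv0\}$, with $\max\emptyset=-\infty$. Define
$$e_j=js-\ell_j,\qquad\kappa_j=2s+d-d/j,\qquad\gamma_j=e_j/\kappa_j,\qquad\gamma=\min_{j\ge1}\gamma_j. \tag{4}$$

Thus $\ell_2$ is the differential order of $\mathcal E$, and $\gamma_1=1/2$. Lemma A.1 gives $\ell_j\le jk$, so for $s>k$ the minimum is attained and positive.

To interpret (4), perturb $f$ by many bumps of width $h$ and height $h^s$. The $j$-th variation then has size $h^{e_j}$. Two laws for the bump heights that share their first $j-1$ moments cannot be reliably distinguished until $n$ is of order $h^{-\kappa_j}$.

### 2.2 The smoothed pilot

Take a kernel $K$ as in Assumption 3.2 below, and set
$$n_0=\lceil\sqrt n\,\rceil,\qquad\mu=n^{1/\{4(2s+d)\}},\qquad M=\lceil4(2s+d)/(s-k)\rceil.$$
From the first $n_0$ observations compute
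$$\widetilde f=\frac1{n_0}\sum_{i\le n_0}K_\mu(\cdot-X_i),\qquad g=K_\mu*\widetilde f.$$
The second convolution turns a bound on $\widetilde f-f$ into bounds on all derivatives of $g$. Fan et al. (2024) use this device for first derivatives of a generic regression estimator.

### 2.3 Frequency blocks and their truncation

Let $\Lambda=\{\mu,2\mu,4\mu,\dots\}$. Put $\Delta_\mu=K_\mu$, and $\Delta_\lambda=K_\lambda-K_{\lambda/2}$ for $\lambda>\mu$. With $u=f-g$, the variation $T_g^{(m)}(u,\dots,u)$ is the sum of the blocks
$$B_{\boldsymbol\lambda}=T_g^{(m)}(\Delta_{\lambda_1}*u,\dots,\Delta_{\lambda_m}*u),\qquad\boldsymbol\lambda\in\Lambda^m.$$
Let $\widehat B_{\boldsymbol\lambda}$ be the average of
$$T_g^{(m)}\big(\Delta_{\lambda_1}*(\delta_{X_{i_1}}-g),\dots,\Delta_{\lambda_m}*(\delta_{X_{i_m}}-g)\big)$$
over distinct indices $i_1,\dots,i_m>n_0$. Given the pilot, it is unbiased for $B_{\boldsymbol\lambda}$.

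After arranging the frequencies so that $\lambda_1\ge\dots\ge\lambda_m$, define
$$N_j(\boldsymbol\lambda)=\big\{\lambda_1^{-d}(\lambda_1\cdots\lambda_j)^{2s+d}\big\}^{1/j},\qquad1\le j\le m. \tag{5}$$
We retain the blocks in $\mathcal K_m=\{\boldsymbol\lambda\in\Lambda^m:\max_jN_j(\boldsymbol\lambda)\le n\}$. There are $O(\log^mn)$ of them.

### 2.4 Summary of the estimator

If $\min g>0$, compute
$$\widehat T_0=T(g)+\Big\{\frac1{n-n_0}\sum_{i>n_0}\mathcal E[g](X_i)-\int\mathcal E[g]\,g\Big\}+\sum_{m=2}^M\frac1{m!}\sum_{\boldsymbol\lambda\in\mathcal K_m}\widehat B_{\boldsymbol\lambda}. \tag{6}$$
Otherwise set $\widehat T_0=0$. The estimator $\widehat T$ is $\widehat T_0$ clipped to $[-n,n]$. Its tuning uses neither $L$ nor the numbers $\ell_j$.

## 3 Theoretical properties

### 3.1 Upper bound and efficiency

**Assumption 3.1 (Integrand and smoothness).** The function $\varphi$ is $C^\infty$ on $\mathbb T^d\times\{z:z_0>0\}$, and $s>k$.

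**Assumption 3.2 (Kernel).** The kernel $K$ is smooth, is supported in $(-1/4,1/4)^d$, and has integral one. Its moments of orders $1,\dots,\lfloor s\rfloor+1$ vanish.

**Theorem 3.1.** Under Assumptions 3.1 and 3.2, for every $L>1$,
$$\sup_{f\in\mathcal F(s,L)}\big[\mathbb E_f\{\widehat T-T(f)\}^2\big]^{1/2}\lesssim n^{-\gamma}. \tag{7}$$
If $s>\ell_2+d/4$, then uniformly over $\mathcal F(s,L)$,
$$\widehat T-T(f)=\frac1n\sum_{i=1}^n\Big\{\mathcal E[f](X_i)-\int\mathcal E[f]\,f\Big\}+o_P(n^{-1/2}). \tag{8}$$

Section C.1 contains the proof. The derivative of $T$ at $f$ in a smooth direction $v$ is $\int\mathcal E[f]v$. The summand in (8) is therefore the efficient influence function in the nonparametric model.

### 3.2 Lower bound

**Theorem 3.2.** Suppose that Assumption 3.1 holds and that $T$ is not constant on smooth positive densities. There is $L_0=L_0(\varphi,s)$ such that, for every $L>L_0$,
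$$R_n\asymp n^{-\gamma}.$$
If $\varphi$ is real analytic, or polynomial in $z$, one may take $L_0=1$.

Section C.2 contains the proof. A condition on $L$ is unavoidable for general smooth $\varphi$, since $T$ may vanish on a neighbourhood of the uniform density.

**Corollary 3.3.** In the setting of Theorem 3.2:

1. We always have $\gamma\ge\gamma_{\rm BM}$. Equality holds under (3). If (3) fails and $s<2k+d/4$, then $\gamma>\gamma_{\rm BM}$.
2. We have $R_n\asymp n^{-1/2}$ if and only if $s\ge\ell_2+d/4$.

### 3.3 Polynomial integrands

For a polynomial integrand, cancellations can make $T$ meaningful at densities with fewer than $k$ derivatives. The same formula gives the rate there.

**Theorem 3.4.** Let $\varphi$ be polynomial in $z$ with smooth coefficients, let $s>\max_j\ell_j/j$, and let $K$ satisfy Assumption 3.2. Then $T(f):=\lim_{i\to\infty}T(K_{2^i}*f)$ exists on $\mathcal F(s,L)$. If $T$ is not constant on smooth positive densities, then $R_n\asymp n^{-\gamma}$ for every $L>1$.

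Corollary 3.3 and Theorem 3.4 are proved in Sections C.3 and C.4.

## 4 Examples

### 4.1 Fisher information and surface area

Condition (3) holds with $k=1$ for the Fisher information $\int|\nabla f|^2/f$ and for the graph area $\int(1+|\nabla f|^2)^{1/2}$. For both, in every dimension and for all $s>1$ and $L>1$,
$$R_n\asymp n^{-1/2}+n^{-4(s-1)/(4s+d)}.$$
This includes the range $1<s<d/4$, where the second-order expansion described in Section 1.1 is insufficient.

### 4.2 Hessian energies

For $1\le p\le d$, let $S_p(A)$ be the sum of the principal $p\times p$ minors of $A$, and consider
$$T(f)=\int f\,S_p(\nabla^2f).$$
The case $p=d$ is the Monge–Ampère energy. The matrix $(\partial S_p/\partial A_{ab})(\nabla^2f)$ is divergence free (Reilly, 1973). Together with homogeneity, this gives $\mathcal E[f]=(p+1)S_p(\nabla^2f)$. Hence $\ell_j=2(j-1)$ for $j\le p+1$, while $\ell_j=-\infty$ for larger $j$. For $s>2p/(p+1)$, Theorem 3.4 gives
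$$\gamma=\min_{1\le j\le p+1}\frac{j(s-2)+2}{2s+d-d/j}.$$

For $1\le j\le p$, cross-multiplication shows that $\gamma_j\le\gamma_{j+1}$ is equivalent to
$$(s-2)\{2sj(j+1)+d(j^2-j-1)\}\ge2d.$$
Among positive $s$, this holds exactly when $s\ge s_j$, where $s_j$ is the unique root above $2$ of the corresponding equation. For $s>2$ the left side increases with $j$, so
$$2+d/4=s_1>s_2>\dots>s_p>2.$$
The rate thus has $p$ elbows. As $s$ decreases, the variations of orders $1,2,\dots,p+1$ determine it in turn.

For example, for $\int f\det\nabla^2f$ in two dimensions, $s_2=(11+\sqrt{217})/12\approx2.144$ and
$$\gamma=\begin{cases}(9s-12)/(6s+4),&4/3<s\le s_2,\\[2pt](2s-2)/(2s+1),&s_2\le s\le5/2,\\[2pt]1/2,&s\ge5/2.\end{cases}$$
Formula (2) would place the root-$n$ threshold at $s=9/2$.

## 5 Conclusion and further work

The Euler–Lagrange expression determines the minimax rate of a smooth integral functional. Its order gives the root-$n$ threshold, and its higher derivatives give the remaining elbows.

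Our estimator requires $s$ to be known, and we have not determined the cost of adaptation. Domains with boundary also need separate treatment, because integration by parts produces boundary functionals with their own rates.

## A Preliminary results

### A.1 Structure of the variations

Call $z_\beta$ a *high variable* if $|\beta|>k$.

**Lemma A.1.** The expression $\mathcal E$ is a polynomial in the high variables, with coefficients smooth in the remaining variables. For $j\ge2$,
$$\ell_j\le jk,\qquad\ell_j\le(j-1)\ell_2.$$
For smooth positive $g$ and smooth $v_1,\dots,v_j$,
$$T_g^{(j)}(v_1,\dots,v_j)=\sum_{\boldsymbol\alpha}\int\mathcal E_{\boldsymbol\alpha}[g]\,v_1\prod_{i=2}^j\partial^{\alpha_i}v_i. \tag{9}$$

*Proof.* Give $z_\beta$ the weight $(|\beta|-k)_+$. A total derivative preserves the stated class of polynomials and raises the largest weight of a monomial by at most one. So $\mathcal E$ belongs to this class, and its monomials have weight at most $k$.

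If $\mathcal E_{\boldsymbol\alpha}\not\equiv0$, it follows that $\sum_i(|\alpha_i|-k)_+\le k$, and hence $|\boldsymbol\alpha|\le jk$. Also $\partial\mathcal E/\partial z_{\alpha_i}\not\equiv0$ for each $i$, so $|\alpha_i|\le\ell_2$.

Integration by parts gives $T_g^{(1)}(v_1)=\int\mathcal E[g]v_1$. Differentiating this identity in the directions $v_2,\dots,v_j$ gives (9). ∎

### A.2 Kernel estimates

Call $G\in C_c^\infty(\mathbb R^d)$ *cancellative* if its moments of orders $0,\dots,\lfloor s\rfloor$ vanish. Taylor's formula then gives
$$\|G_\lambda*w\|_\infty\lesssim\lambda^{-s}\|w\|_{C^s}. \tag{10}$$
The function $\Psi=K-K_{1/2}$ and all its derivatives are cancellative, and $\Delta_\lambda=\Psi_\lambda$ for $\lambda>\mu$.

Since $\partial_tK_t(x)=t^{-1}\operatorname{div}\{xK_t(x)\}$, we also have
$$\Psi_\lambda=\lambda^{-1}\sum_{a=1}^d\partial_a\{(\Psi^a)_\lambda\},\qquad\Psi^a(x)=\int_{1/2}^1x_aK_t(x)\,\frac{dt}t. \tag{11}$$
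Each $\Psi^a$ is cancellative by Assumption 3.2.

## B Supporting results for the upper bound

Throughout this appendix, Assumptions 3.1 and 3.2 hold and $f\in\mathcal F(s,L)$.

### B.1 The pilot

**Lemma B.1.** There is an event $\mathcal A$, determined by the pilot sample and of probability $1-O(n^{-4})$, on which $g\ge1/(2L)$, $\|u\|_{C^s}\lesssim1$, and
$$\|\partial^\beta u\|_\infty\lesssim\mu^{|\beta|-s}\quad(|\beta|<s),\qquad\|\partial^\beta g\|_\infty\lesssim\mu^{(|\beta|-s)_+}\quad(\text{each fixed }\beta). \tag{12}$$

*Proof.* The summands of $\widetilde f(x)$ have magnitude and variance $O(\mu^d)$. Bernstein's inequality gives
$$\mathbb P\{|\widetilde f(x)-K_\mu*f(x)|>\mu^{-s}\}\le2\exp(-cn_0\mu^{-2s-d})\le2\exp(-cn^{1/4}).$$
The function inside the absolute value has Lipschitz constant $O(\mu^{d+1})$, and $\|K_\mu*f-f\|_\infty\lesssim\mu^{-s}$. A union bound over a grid of polynomial size therefore gives $\|\widetilde f-f\|_\infty\lesssim\mu^{-s}$ with the required probability.

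On this event, for every fixed $\beta$,
$$\|\partial^\beta(g-K_\mu*f)\|_\infty\le\|\partial^\beta K_\mu\|_1\|\widetilde f-f\|_\infty\lesssim\mu^{|\beta|-s}.$$
Interpolation between the orders $\lfloor s\rfloor$ and $\lfloor s\rfloor+1$ shows that $\|g-K_\mu*f\|_{C^s}\lesssim1$. Hence $\|u\|_{C^s}\lesssim1$.

For $|\beta|<s$, Taylor's formula gives $\|\partial^\beta(K_\mu*f-f)\|_\infty\lesssim\mu^{|\beta|-s}$. For $|\beta|\ge s$, the kernel $\partial^\beta K$ is cancellative, so $\|\partial^\beta(K_\mu*f)\|_\infty\lesssim\mu^{|\beta|-s}$. This proves (12), and the lower bound on $g$ follows for large $n$. ∎

In the rest of this appendix we condition on a pilot sample in $\mathcal A$. We write $\|\cdot\|_{\mathbb P}$ for the conditional $L_2$ norm.

### B.2 Representation of a block

Put
$$\theta=\min\Big\{\inf_{j\ge2}\gamma_j,\ \frac34,\ \frac{s+1}{2s}\Big\}.$$
Then $\gamma=\min\{\theta,1/2\}$, and $e_j\ge\theta\kappa_j$ for $j\ge2$.

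By symmetry, it suffices to treat blocks with $\lambda_1\ge\dots\ge\lambda_m$, where $2\le m\le M$. Set $\rho_i=\lambda_i/\lambda_{i+1}$ for $i<m$ and $\rho_m=\lambda_m$, so that $\lambda_i=\rho_i\cdots\rho_m$. Define
$$W(\boldsymbol\lambda)=\rho_1^{-s-1}\prod_{i=2}^m\rho_i^{-\theta\kappa_i}.$$

**Lemma B.2.** We have $\|\mathcal E[g]\|_\infty\lesssim n^{1/2-\gamma}$. Moreover, as a form in finite signed measures $w_1,\dots,w_m$, the expression $T_g^{(m)}(\Delta_{\lambda_1}*w_1,\dots,\Delta_{\lambda_m}*w_m)$ is a sum of boundedly many terms
$$\int A\prod_{i=1}^m(G_i*w_i), \tag{13}$$
where
$$\|A\|_\infty\lesssim W(\boldsymbol\lambda)\prod_i\lambda_i^s,\qquad\|G_i\|_1\lesssim1,\qquad\|G_i\|_2\lesssim\lambda_i^{d/2},\qquad\|G_i*u\|_\infty\lesssim\lambda_i^{-s}.$$

*Proof.* **Step 1: the coefficients.** Fix $\boldsymbol\alpha=(\alpha_2,\dots,\alpha_m)$ with $\mathcal E_{\boldsymbol\alpha}\not\equiv0$, and put
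$$b_i=is-|\alpha_2|-\dots-|\alpha_i|.$$
Then $b_1=s$. For $i\ge2$ we have $\mathcal E_{(\alpha_2,\dots,\alpha_i)}\not\equiv0$, so $b_i\ge e_i\ge\theta\kappa_i$.

Write $\mathcal E_{\boldsymbol\alpha}$ as a polynomial in the high variables, and take a monomial with nonzero coefficient. Let $z_{\beta_1},\dots,z_{\beta_q}$ be its factors of order greater than $s$, listed with multiplicity. We allow $q=0$. The derivative of $\mathcal E_{\boldsymbol\alpha}$ in these $q$ variables is not identically zero. Definition 2.1 therefore gives
$$|\boldsymbol\alpha|+\sum_{r=1}^q|\beta_r|\le\ell_{m+q}.$$
It follows that
$$\sum_{r=1}^q(|\beta_r|-s)\le b_m-e_{m+q}\le b_m-\theta\kappa_m, \tag{14}$$
where we used that $\kappa_j$ increases with $j$.

At $g$, the coefficient and the other factors of the monomial are bounded. By (12), one further derivative in $x$ costs at most a factor $\mu$. Since $\mu\le\rho_m$ and $b_m\ge\theta\kappa_m$, we obtain
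$$\|\mathcal E_{\boldsymbol\alpha}[g]\|_\infty+\mu^{-1}\|\nabla(\mathcal E_{\boldsymbol\alpha}[g])\|_\infty\lesssim\rho_m^{\,b_m-\theta\kappa_m}. \tag{15}$$

For $\mathcal E$ itself, the same argument bounds the exponent of $\mu$ by $s-e_{1+q}\le s-2s\gamma$. As $\mu^{2s}\le n$, this proves the first assertion.

**Step 2: the frequencies.** Apply (9) with
$$G_1=\Delta_{\lambda_1},\qquad G_i=\lambda_i^{-|\alpha_i|}\partial^{\alpha_i}\Delta_{\lambda_i}\quad(i\ge2),\qquad A=\mathcal E_{\boldsymbol\alpha}[g]\prod_{i\ge2}\lambda_i^{|\alpha_i|}.$$
The $L_1$ and $L_2$ bounds on $G_i$ follow by scaling. The bound on $G_i*u$ follows from (10) if $\lambda_i>\mu$, and from $\|u\|_\infty\lesssim\mu^{-s}$ if $\lambda_i=\mu$. We also have the identity
$$\prod_{i\ge2}\lambda_i^{|\alpha_i|}\prod_{i\ge1}\lambda_i^{-s}=\prod_{i\ge1}\rho_i^{-b_i}.$$
With (15), it gives
$$\|A\|_\infty\prod_i\lambda_i^{-s}\lesssim\rho_1^{-s}\prod_{i\ge2}\rho_i^{-\theta\kappa_i}=\rho_1W(\boldsymbol\lambda).$$
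This proves the lemma when $\rho_1=1$.

**Step 3: an isolated top frequency.** If $\rho_1>1$, then $\lambda_1>\mu$. Substitute (11) for $\Delta_{\lambda_1}$ and integrate by parts once. This gains a factor $\lambda_1^{-1}$. The derivative costs $\mu$ if it falls on the coefficient, and $\lambda_i$ if it falls on factor $i\ge2$. Both are at most $\lambda_2$, so the net gain is $\rho_1^{-1}$. The new kernels $(\Psi^a)_{\lambda_1}$ and $\lambda_i^{-1}\partial_aG_i$ obey the bounds of Step 2, for the same reasons. ∎

### B.3 The stochastic error of a block

**Lemma B.3.** We have
$$|B_{\boldsymbol\lambda}|\lesssim W(\boldsymbol\lambda),\qquad\|\widehat B_{\boldsymbol\lambda}-B_{\boldsymbol\lambda}\|_{\mathbb P}\lesssim W(\boldsymbol\lambda)\sum_{j=1}^m\{N_j(\boldsymbol\lambda)/n\}^{j/2}.$$

*Proof.* The first bound follows by taking $w_i=u$ in Lemma B.2.

For the second, consider one term (13). Write $\delta_X-g=u+(\delta_X-f)$ in each argument and expand. The estimation error is a sum of U-statistics $U_I$, indexed by the nonempty sets $I\subset\{1,\dots,m\}$. The kernel of $U_I$ is obtained by centering, in each of its arguments, the function
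$$H_I(y)=\int A_I(x)\prod_{i\in I}G_i(x-y_i)\,dx,\qquad A_I=A\prod_{i\notin I}(G_i*u).$$
Here $\|A_I\|_\infty\lesssim W\prod_{i\in I}\lambda_i^s$.

Let $j=|I|$. Two summands of $U_I$ are uncorrelated unless they use the same set of observations. Centering is an orthogonal projection, and $f\le L$. Hence
$$\|U_I\|_{\mathbb P}^2\lesssim n^{-j}\int H_I(y)^2\,dy.$$
Let $i_0=\min I$. The Cauchy–Schwarz inequality gives
$$H_I(y)^2\le\|A_I\|_\infty^2\|G_{i_0}\|_1\int|G_{i_0}(x-y_{i_0})|\prod_{i\in I\setminus\{i_0\}}G_i(x-y_i)^2\,dx.$$
Integrating in $y$ and using the ordering of the frequencies, we get
$$\int H_I^2\lesssim W^2\lambda_{i_0}^{2s}\prod_{i\in I\setminus\{i_0\}}\lambda_i^{2s+d}\le W^2\lambda_1^{2s}\prod_{i=2}^j\lambda_i^{2s+d}=W^2N_j^j.$$
Summing over $I$ completes the proof. ∎

### B.4 Summation over blocks

**Lemma B.4.** With sums taken over decreasingly ordered tuples in $\Lambda^m$,
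$$\sum_{N_j>n}W\lesssim n^{-\theta}\qquad(1\le j\le m), \tag{16}$$
$$\sum_{N_j\le n}W\,(N_j/n)^{j/2}\lesssim n^{-\theta}\qquad(2\le j\le m), \tag{17}$$
$$\sum_{N_1\le n}W\,(N_1/n)^{1/2}\lesssim n^{-\gamma}\mu^{-\gamma d/2}. \tag{18}$$

*Proof.* In terms of the ratios $\rho_i$, definition (5) reads
$$N_j=\prod_{i<j}\rho_i^{(i/j)\kappa_i}\prod_{i\ge j}\rho_i^{\kappa_j}.$$
The exponent of $\rho_i$ equals $\kappa_i$ if $i=j$, and is strictly smaller than $\kappa_i$ otherwise. Also $W\le\prod_i\rho_i^{-\theta\kappa_i}$, because $s+1\ge2s\theta$. Thus, for some $c>0$,
$$W\le N_j^{-\theta}\prod_{i\ne j}\rho_i^{-c}. \tag{19}$$

Fix all ratios except $\rho_j$. Then $N_j$ runs through a geometric progression with ratio $2^{\kappa_j}$. The sum of $N_j^{-\theta}$ over $N_j>n$ is $O(n^{-\theta})$. For $j\ge2$ we have $j/2>\theta$, so the sum of $N_j^{-\theta}(N_j/n)^{j/2}$ over $N_j\le n$ is also $O(n^{-\theta})$. Both bounds are uniform in the other ratios, and the product in (19) has a bounded sum over those ratios. This proves (16) and (17).

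For (18), note that $(N_1/n)^{1/2}\le(N_1/n)^\gamma$ when $N_1\le n$, and that $N_1=\prod_i\rho_i^{2s}$. We have $2s\gamma\le s$, and $\theta\kappa_i-2s\gamma\ge\gamma d/2$ for $i\ge2$. Each summand is therefore at most
$$n^{-\gamma}\rho_1^{-1}\prod_{i\ge2}\rho_i^{-\gamma d/2}.$$
Summing these geometric series, with $\rho_m\ge\mu$, gives (18). ∎

## C Proofs of the main results

### C.1 Proof of Theorem 3.1

Condition on a pilot sample in $\mathcal A$. Along the segment from $g$ to $f$, the arguments of $\varphi$ stay in a fixed compact subset of its domain. Also $|u|_k\lesssim\mu^{k-s}$. By Taylor's formula and the choice of $M$,
$$T(f)=T(g)+\int\mathcal E[g]\,u+\sum_{m=2}^M\frac1{m!}T_g^{(m)}(u,\dots,u)+O(n^{-1}).$$

By (10) and $s>k$, the series $u=\sum_{\lambda\in\Lambda}\Delta_\lambda*u$ converges absolutely in $|\cdot|_k$. Direct differentiation of (1) shows that $T_g^{(m)}$ is continuous for this norm. Thus $T_g^{(m)}(u,\dots,u)=\sum_{\boldsymbol\lambda}B_{\boldsymbol\lambda}$.

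Subtract the expansion from (6). Each omitted block has $N_j>n$ for some $j$, so Lemma B.3 and (16) bound the omitted blocks. Lemma B.3, (17), (18) and Minkowski's inequality bound the error in the retained blocks. We obtain
$$\widehat T_0-T(f)=\frac1{n-n_0}\sum_{i>n_0}\Big\{\mathcal E[g](X_i)-\int\mathcal E[g]f\Big\}+Z_n,\qquad\|Z_n\|_{\mathbb P}\lesssim n^{-\theta}+n^{-\gamma}\mu^{-\gamma d/2}. \tag{20}$$
By Lemma B.2, the average in (20) has conditional $L_2$ norm $O(n^{-\gamma})$.

Since $T$ is bounded on $\mathcal F(s,L)$, clipping does not increase the error for large $n$. The complement of $\mathcal A$ contributes $O(n^2\cdot n^{-4})$ to the mean squared error. This proves (7).

For $j\ge2$, rearranging (4) gives
$$\gamma_j\ge\frac12\iff s\ge\frac{\ell_j}{j-1}+\frac d{2j}, \tag{21}$$
and likewise with strict inequalities. By Lemma A.1, the threshold on the right is largest at $j=2$, where it equals $\ell_2+d/4$.

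Suppose that $s>\ell_2+d/4$. Since $\gamma_j\to\infty$, we then have $\theta>1/2$, and $\|Z_n\|_{\mathbb P}=o(n^{-1/2})$. The expression $\mathcal E$ involves only derivatives of order at most $\ell_2<s$. So (12) gives $\|\mathcal E[g]-\mathcal E[f]\|_\infty\to0$, uniformly on $\mathcal A$. We may therefore replace $g$ by $f$ in (20) at a cost $o_P(n^{-1/2})$. Including the $n_0=o(n)$ pilot observations has the same cost, and clipping is inactive with probability tending to one. This proves (8). ∎

### C.2 Proof of Theorem 3.2

Only the lower bound remains. We perturb a smooth positive density $f_0$, chosen below, and take
$$L_0=\max\{\|f_0\|_{C^s},\,1/\min f_0\}.$$

First suppose that $\gamma=1/2$. Since $T$ is not constant, there are $f_0$ and a smooth $v$ with $\int v=0$ and $T_{f_0}^{(1)}(v)\ne0$. For small fixed $\varepsilon$, the laws of the sample under $f_0$ and $f_0+\varepsilon n^{-1/2}v$ have total variation distance at most $1/4$. The values of $T$ differ by order $n^{-1/2}$, so the two-point bound applies.

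Now suppose that $\gamma=\gamma_j<1/2$, where $j\ge2$.

**Step 1: a bump detected by the $j$-th variation.** Choose $\boldsymbol\alpha^*$ and $(x_0,z)$ with $|\boldsymbol\alpha^*|=\ell_j$ and $\mathcal E_{\boldsymbol\alpha^*}(x_0,z)\ne0$. Choose $f_0$ whose derivatives at $x_0$ are given by $z$. Such a density is obtained by gluing the corresponding Taylor polynomial, on a small neighbourhood of $x_0$, to a suitable positive constant.

Let $V$ be the space of functions in $C_c^\infty((0,1)^d)$ with integral zero. On $V^j$ define
$$Q_x(v_1,\dots,v_j)=\sum_{|\boldsymbol\alpha|=\ell_j}\mathcal E_{\boldsymbol\alpha}[f_0](x)\int v_1\prod_{i\ge2}\partial^{\alpha_i}v_i.$$
A change of variables in (9) gives, uniformly in $x$,
$$T_{f_0}^{(j)}\Big(v_1\Big(\frac{\cdot-x}h\Big),\dots,v_j\Big(\frac{\cdot-x}h\Big)\Big)=h^{d-\ell_j}\{Q_x(v_1,\dots,v_j)+O(h)\}. \tag{22}$$
Letting $h\to0$ shows that $Q_x$ is symmetric.

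We claim that $Q_{x_0}\ne0$. Fix $y_0\in(0,1)^d$. For $i\ge2$, choose $v_i\in V$ equal to $(y-y_0)^{\alpha_i^*}/\alpha_i^*!$ near $y_0$. The function
$$\sum_{|\boldsymbol\alpha|=\ell_j}\mathcal E_{\boldsymbol\alpha}(x_0,z)\prod_{i\ge2}\partial^{\alpha_i}v_i$$
has compact support in $(0,1)^d$ and equals $\mathcal E_{\boldsymbol\alpha^*}(x_0,z)$ at $y_0$. It is therefore nonconstant, and it has nonzero integral against some $v_1\in V$. This proves the claim.

By polarization, there is $v\in V$ with $Q_{x_0}(v,\dots,v)\ne0$. Fix a small cube $U$ of side $\eta$ on which $x\mapsto Q_x(v,\dots,v)$ has constant sign and is bounded away from zero.

**Step 2: the priors.** Let $h=\eta/\lceil\eta n^{1/\kappa_j}\rceil$. Partition $U$ into cubes $U_r$ of side $h$ with lower corners $x_r$. There are $\eta^dh^{-d}$ of them. Put $v_r=v((\cdot-x_r)/h)$ and
$$f_\omega=f_0+\varepsilon h^s\sum_r\omega_rv_r,\qquad\omega_r\in[0,1].$$
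The supports are disjoint, so $\|f_\omega-f_0\|_{C^s}\le C\varepsilon$. For small fixed $\varepsilon$, all the $f_\omega$ belong to $\mathcal F(s,L)$.

For $\iota\in\{0,1\}$, define the probability measure
$$\nu_\iota=\frac12\delta_0+2^{-j}\sum_{\substack{0\le i\le j\\i\equiv\iota\ (\mathrm{mod}\ 2)}}\binom ji\delta_{i/j}.$$
Their difference is a multiple of a $j$-th finite difference. Their moments thus agree through order $j-1$ and differ at order $j$. Under prior $\iota$, let the $\omega_r$ be independent with law $\nu_\iota$.

**Step 3: separation of the functional.** Disjointness of the supports gives
$$T(f_\omega)-T(f_0)=\sum_r\tau_r(\omega_r),\qquad\tau_r(t)=T(f_0+t\varepsilon h^sv_r)-T(f_0).$$
Choose $M'\ge j$ with $(M'+1)(s-k)>e_j$. Taylor's formula and (9) give, uniformly in $r$ and $t\in[0,1]$,
$$\tau_r(t)=\sum_{i=1}^{M'}c_{r,i}t^i+O(h^{d+(M'+1)(s-k)}),\qquad|c_{r,i}|\lesssim h^{d+e_i}. \tag{23}$$
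Terms with $e_i=\infty$ vanish. By (22), the $c_{r,j}$ have a common sign and magnitude of order $h^{d+e_j}$.

For $i>j$ we have $e_i\ge\gamma\kappa_i>\gamma\kappa_j=e_j$, so these terms are $o(h^{d+e_j})$. The terms with $i<j$ have equal means under the two priors. The prior means of $T(f_\omega)$ therefore differ by an amount
$$\Gamma\asymp h^{e_j}\asymp n^{-\gamma}.$$

By independence, each prior variance is $O(\max_{i\le j}h^{d+2e_i})$. For $i\le j$,
$$e_j-e_i\le\gamma(\kappa_j-\kappa_i)<d/2.$$
Both variances are thus $o(\Gamma^2)$.

**Step 4: closeness of the mixtures.** Label each observation by the cube $U_r$ containing it, or as lying outside $U$. Since $\int v=0$, the law of the labels does not depend on $\omega$. Given the labels, the groups of observations in different cubes are independent under either mixture.

Let $n_r$ be the number of observations in $U_r$. Put $p_r=\int_{U_r}f_0$ and $\psi_r=\varepsilon h^sv_r/f_0$. Under the density $f_0/p_r$ on $U_r$, the function $\psi_r$ has mean zero and a variance $\sigma_r^2$ satisfying
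$$np_r\sigma_r^2\le C\varepsilon^2nh^{2s+d}\le C\varepsilon^2h^{d/j}. \tag{24}$$
Relative to the $n_r$-fold product of this density, the two mixtures have likelihoods
$$\mathcal L_\iota=\int\prod_{i=1}^{n_r}\{1+t\psi_r(Y_i)\}\,\nu_\iota(dt)\ge\frac12.$$
The lower bound comes from the atom at zero.

Expand the product. Terms indexed by different subsets of the observations are orthogonal, and those of degree less than $j$ cancel in $\mathcal L_0-\mathcal L_1$. The conditional squared Hellinger distance in this cube is therefore at most
$$\mathbb E(\mathcal L_0-\mathcal L_1)^2\le\sum_{i\ge j}\binom{n_r}i\sigma_r^{2i}.$$

Squared Hellinger distance is subadditive over products, and $\mathbb E\binom{n_r}i\le(np_r)^i/i!$. Average over the labels and apply (24). The squared Hellinger distance between the full mixtures is at most
$$\sum_r\sum_{i\ge j}\frac{(np_r\sigma_r^2)^i}{i!}\le C'h^{-d}(\varepsilon^2h^{d/j})^j=C'\varepsilon^{2j},$$
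where $C'$ does not depend on $\varepsilon\le1$. Choose $\varepsilon$ so that their total variation distance is at most $1/4$.

**Step 5: reduction to testing.** By Step 3 and Chebyshev's inequality, $T(f_\omega)$ lies within $\Gamma/4$ of its prior mean with probability tending to one. Suppose that an estimator had error at least $\Gamma/4$ with probability at most $1/4$, at every $f\in\mathcal F(s,L)$. Choosing the prior mean nearer to the estimate would give a test whose two error probabilities sum to at most $1/2+o(1)$. By Step 4, this sum is at least $3/4$. Hence $R_n\gtrsim\Gamma\asymp n^{-\gamma}$.

**Step 6: the value of $L_0$.** Suppose that $\varphi$ is analytic, or polynomial in $z$. In Step 1, the function $\mathcal E_{\boldsymbol\alpha^*}(x_0,\cdot)$ is then analytic on a connected set. It is therefore nonzero at points $z$ arbitrarily close to $(1,0,\dots,0)$. Such $z$ are realized by adding to $1$ a small linear combination of fixed smooth functions with integral zero. Thus $f_0$ can be chosen arbitrarily close to $1$ in $C^s$.

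In the case $\gamma=1/2$, choose a smooth positive density $f$ with $T(f)\ne T(1)$. The function $t\mapsto T(1+t(f-1))$ is analytic and nonconstant on $[0,1]$, so its derivative is nonzero at arbitrarily small $t$. In both cases every $L>1$ is allowed. ∎

### C.3 Proof of Corollary 3.3

Lemma A.1 gives $\gamma_j\ge j(s-k)/\kappa_j$. The sequence
$$j/\kappa_j=j^2/\{j(2s+d)-d\}$$
is strictly increasing for $j\ge2$. Hence $\gamma_j\ge4(s-k)/(4s+d)$ for $j\ge2$, with equality exactly when $j=2$ and $\ell_2=2k$.

Collecting the terms of highest order in $\mathcal E$ gives
$$\sum_{|\zeta|=2k}\frac{\partial\mathcal E}{\partial z_\zeta}\xi^\zeta=(-1)^k\sum_{|\alpha|=|\beta|=k}\frac{\partial^2\varphi}{\partial z_\alpha\partial z_\beta}\xi^{\alpha+\beta}.$$
So $\ell_2=2k$ is equivalent to (3), which proves the first statement. The second follows from (21), whose threshold is largest at $j=2$. ∎

### C.4 Proof of Theorem 3.4

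The condition on $s$ says that every $e_j$ is positive. Only finitely many $e_j$ are finite, so $\gamma>0$ and $\theta>0$.

Take $g=1$, $\mu=1$ and $n_0=0$, and let $M$ be at least the degree of $\varphi$. Then $\|u\|_{C^s}\lesssim1$. The functions $\mathcal E[g]$ and $\mathcal E_{\boldsymbol\alpha}[g]$ are fixed and smooth, so the conclusions of Step 1 of Lemma B.2 are immediate. The rest of that proof, and Lemmas B.3 and B.4, do not use $s>k$.

We have $K_{2^i}*f=1+\sum_{\lambda\le2^i}\Delta_\lambda*u$, and Taylor's formula at $1$ is exact. Since $\sum_{\boldsymbol\lambda}W(\boldsymbol\lambda)<\infty$, the limit defining $T(f)$ exists and equals
$$T(1)+\int\mathcal E[1]u+\sum_{m=2}^M\frac1{m!}\sum_{\boldsymbol\lambda\in\Lambda^m}B_{\boldsymbol\lambda}.$$
The derivation of (20) now gives the upper bound.

The densities used in Section C.2 are smooth, so on them this limit agrees with (1). That proof uses $s>k$ only to control the remainder in (23). The remainder vanishes once $M'$ is at least the degree of $\varphi$. The lower bound therefore holds for every $L>1$. ∎
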